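\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
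\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Monodromy groups of abelian varieties]{Monodromy groups of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The connected geometric $\ell$-adic monodromy group of an abelian variety over a finitely generated field of characteristic $p$ is a semisimple group with a faithful representation. Pink asked which groups and representations arise in this way. We give a necessary condition in terms of rational forms and Newton slopes, and prove that it is sufficient, up to multiplicities, for all groups without factors of type $A$. We also prove that every simply connected semisimple group is the whole monodromy group of an abelian variety in every characteristic $p$. For example, $E_8$ occurs in dimension $248$, and exactly five nontrivial irreducible representations can appear with it.
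\end{abstract}

\maketitle

\section{Introduction}

\subsection{From group actions to monodromy}

The connected monodromy group of a family of complex abelian varieties is semisimple, its simple factors are classical, and they act through minuscule weights. This goes back to Satake (see \cite[\S1.3]{Del79}), and the reason is that the Hodge cocharacter has only two weights on $H^1$. In characteristic $p$ one has instead the Newton cocharacter, whose weights are rational numbers between $0$ and $1$. This leaves room for other groups, but there is no analytic uniformization with which to construct them.

We give a construction that takes place entirely in characteristic $p$. Fix distinct primes $p$ and $\ell$, and put $\bk=\ol{\mathbf F}_p$ and $L=W(\bk)[1/p]$. Let $A$ be an abelian variety over a finitely generated field $E$ of characteristic $p$. Its \emph{monodromy group} is the identity component of the Zariski closure of the image of $\Gal(E^{\rm sep}/E\bk)$ in $\GL(V_\ell A\otimes\Qbar_\ell)$. The group and this representation form the \emph{monodromy pair} of $A$.

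By an \emph{action} of a $\Q$-group $I$ on a polarized abelian variety $A_0$ over $\bk$ we mean a homomorphism from $I$ to the $\Q$-group
\[
\{\alpha\in\End^0(A_0):\alpha^\dagger\alpha=1\},
\]
where $\dagger$ is the Rosati involution. Then $I$ acts on $V_\ell A_0$ and on the isocrystal $(N,F_0)$ of $A_0$. Each $b\in I(L)$ has a Newton cocharacter $\nu_b$ and defines a new isocrystal $(N,bF_0)$; see \S\ref{s:prelim}.

\begin{theorem}\label{thm:A}
Let $I$ be a simply connected semisimple $\Q$-group acting with finite kernel on a polarized abelian variety $A_0$ over $\bk$. Assume that:
\begin{enumerate}
\item[(i)] $I_{\Q_p}$ has no anisotropic simple factor;
\item[(ii)] there is $b\in I(L)$ such that $\nu_b$ is nontrivial on every $\Q$-simple factor of $I$ and all slopes of $(N,bF_0)$ lie in $[0,1]$.
\end{enumerate}
Then some abelian variety over a global field of characteristic $p$ has as its monodromy pair the image of $I$ in $\GL(V_\ell A_0\otimes\Qbar_\ell)$, with its tautological representation.
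\end{theorem}

By Kneser's theorem, anisotropic simple $p$-adic groups have type $A$ (see \cite[Theorem~6.5]{PR94}). Hence (i) is automatic for all other types.

\begin{corollary}\label{cor:A}
For every $p$, every simply connected semisimple group over $\Qbar_\ell$ is the monodromy group of an abelian variety over a global field of characteristic $p$.
\end{corollary}

\begin{corollary}\label{cor:B}
For every $p$, the least dimension of an abelian variety in characteristic $p$ with monodromy group $G_2$, $F_4$ or $E_8$ is $7$, $26$ or $248$, respectively.
\end{corollary}

The positivity of the Rosati involution makes $I(\R)$ compact. A $p$-arithmetic subgroup $\Gamma\subset I(\Q)$ is therefore cocompact in $I(\Q_p)$. We build a $\Gamma$-invariant analytic family of abelian varieties near $A_0$, and use cocompactness to prove a Liouville theorem for its parameter space. A count of sections then shows that taking the Zariski closure of the family creates no monodromy outside $I$.

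Several ingredients are borrowed. The family is a two-dimensional slice of a chart of Fargues and Scholze \cite[\S V.3]{FS21}, combined with the uniformization of Rapoport and Zink \cite{RZ96}. The count of sections follows ideas of Hartshorne \cite{Har68} and Nori \cite{Nor83} on subvarieties with positive normal bundle. The lower bound for the monodromy adapts Chai's argument with Hecke correspondences \cite{Cha05}.

\subsection{An application to a question of Pink}

The following problem is recorded in the introduction of \cite{Bul05}.

\begin{question}[Pink]\label{q:Pink}
Find necessary or sufficient criteria for a group with a faithful representation to arise from an abelian scheme in characteristic $p$.
\end{question}

Let $G$ be a nontrivial connected semisimple group over $\Qbar$. Let $\Lambda$ be a finite set of nontrivial irreducible representations of $G$ whose sum is faithful. We say that $(G,\Lambda)$ \emph{occurs in characteristic $p$} if some abelian variety $A$ as above has monodromy group $G$, and $\Lambda$ is the set of nontrivial constituents of $V_\ell A\otimes\Qbar_\ell$. The \emph{width} of a rational cocharacter on a representation is the difference between its largest and smallest weights.

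\begin{definition}\label{def:datum}
A \emph{Newton datum} for $(G,\Lambda)$ consists of a $\Q$-form $I$ of the simply connected cover of $G$ and an element $b\in I(L)$ such that:
\begin{enumerate}
\item $I(\R)$ is compact and $\Lambda$ is stable under $\Gal(\Qbar/\Q)$;
\item $\nu_b$ is nontrivial on every $\Q$-simple factor of $I$;
\item $\nu_b$ has width at most $1$ on every member of $\Lambda$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:B}
If $(G,\Lambda)$ occurs in characteristic $p$, then it has a Newton datum. Conversely, it occurs if it has a Newton datum for which $I_{\Q_p}$ has no anisotropic simple factor.

In particular, when $G$ has no factor of type $A$, the pair $(G,\Lambda)$ occurs in characteristic $p$ if and only if it has a Newton datum.
\end{theorem}

The criterion can be evaluated from tables of root systems. We label representations by their dimensions.

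\begin{corollary}\label{cor:C}
Let $G$ be $G_2$, $F_4$ or $E_8$, and let $p$ be any prime. Then $(G,\Lambda)$ occurs in characteristic $p$ if and only if $\Lambda$ is contained, respectively, in
\[
\{7\},\qquad \{26,\ 52\},\qquad \{248,\ 3875,\ 27000,\ 30380,\ 147250\}.
\]
\end{corollary}

\begin{remark}
Here is how these results compare with earlier work.
\begin{enumerate}
\item Zarhin \cite{Zar85} conjectured that only classical groups and minuscule weights appear over any finitely generated field, and proved it for ordinary abelian varieties. Pink \cite{Pin98} proved it in characteristic zero. Broe and Jiang \cite{BJ26} recently proved it in characteristic $p$ in dimension at most $4$, where they classify the monodromy.

\item The conjecture is false in general, by examples of B\"ultel \cite{Bul05,Bul22} and examples arising from Katz's exponential sums \cite{Kat90}; see \cite[\S1.1]{BJ26}. The closest result to ours is that of \cite{Bul05}. For any faithful representation of a semisimple group $G$, B\"ultel constructs a family whose monodromy group \emph{covers} $G$ and whose monodromy representation \emph{contains} the given one. Thus nothing restricts the quotients of monodromy pairs.

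\item Our results concern the whole pair, which is restricted, as Corollary~\ref{cor:C} shows. For another example, a nontrivial Newton cocharacter of a form of $\SL_2$ has width at least $n$ on $\mathrm{Sym}^n$. Hence $\mathrm{PGL}_2$ is never a monodromy group, and simple connectedness cannot be dropped from Corollary~\ref{cor:A}.
\end{enumerate}
\end{remark}

\begin{remark}
Theorem~\ref{thm:B} leaves undecided the pairs all of whose Newton data have an anisotropic factor at $p$. For such a factor our family may have only one parameter, and the Liouville theorem needs two. We also do not classify multiplicities or component groups.
\end{remark}

\section{Preliminaries on abelian varieties and isocrystals}\label{s:prelim}

\begin{notation}
We fix embeddings of $\Qbar$ into $\Qbar_p$, $\Qbar_\ell$ and $\mathbf C$, and use the following symbols.

\smallskip
\begin{tabular}{p{2cm}p{12cm}}
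$\sigma$ & the Frobenius automorphism of $L$\\
$B(H)$ & the set of $\sigma$-conjugacy classes in $H(L)$, for a $\Q_p$-group $H$\\
$\nu_b$ & the rational cocharacter of $H_L$ giving the slope decomposition of $(V\otimes L,b\sigma)$ for every representation $V$ of $H$\\
$\kappa(b)$ & the Kottwitz invariant of $b$, in the Galois coinvariants of $\pi_1(H)$\\
$\alpha_i,\ \omega_i,\ \omega_i^\vee$ & simple roots, fundamental weights and fundamental coweights, numbered as in \cite{Bou68}\\
$C$ & a complete algebraically closed nontrivially valued field over $\bk$
\end{tabular}
\end{notation}

\begin{theorem}[{\cite[1.3.9, 3.4.13]{Del80}, \cite[Theorems~1.4 and~1.6]{Chi04}}]\label{thm:indep}
The monodromy group of $A$ is semisimple. The monodromy pair, descended to $\Qbar$, is independent of $\ell$ up to isomorphism. It is also the monodromy pair of an abelian variety over a global field.
\end{theorem}

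Chin works over curves with connected arithmetic monodromy groups, whose derived groups are ours. To pass to a curve, spread $A$ out over a smooth variety over $\bk$. The image of its fundamental group on finitely many Tate modules has an open Frattini subgroup, so Bertini's theorem gives a curve with the same image.

\begin{theorem}[{\cite{Kot85,Kot97}, \cite[\S2]{RR96}}]\label{thm:Kot}
Let $H$ be a connected semisimple group over $\Q_p$.
\begin{enumerate}
\item[(a)] A class $b\in B(H)$ is determined by $\kappa(b)$ and the dominant conjugate of $\nu_b$, which is Galois invariant. The cocharacter $\nu_{b'}$ lies in the convex hull of the Weyl orbit of $\nu_b$ if and only if, on every representation, the Newton polygon of $b'$ lies on or above that of $b$.
\item[(b)] Let $H$ be quasi-split. For a standard Levi subgroup $M$ and a cocharacter $\mu$ of the maximal torus, the average of $\mu$ under the Galois group and the Weyl group of $M$ is a Newton cocharacter. Every dominant $\nu_b$ arises in this way, with $M$ its centralizer and $\mu$ a representative of $\kappa(b)$.
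\item[(c)] Let $H$ be quasi-split and adjoint. Then $\kappa$ identifies $H^1(\Q_p,H)$ with the coinvariants of $\pi_1(H)$. If $J$ is the inner form with invariant $\kappa_0$, there is a bijection $B(J)\to B(H)$ that preserves $\nu$ and adds $\kappa_0$ to $\kappa$.
\item[(d)] A class with $\kappa(b)=0$ comes from the simply connected cover of $H$.
\end{enumerate}
\end{theorem}

For (d), lift $b$ to a class with $\kappa=0$ in a $z$-extension, and $\sigma$-conjugate it into the derived group. When $H$ is simply connected, we write $b'\le b$ for the relation in (a). In that case the class of $b$ is trivial if and only if $\nu_b$ is.

Suppose that $I$ acts on $A_0$. The part $N_s$ of slope $s$ in $(N,F_0)$ is a representation of $I_L$, and
\begin{equation}\label{eq:slopes}
\text{the slopes of $bF_0$ on $N_s$ are $s$ plus the weights of $\nu_b$ on $N_s$.}
\end{equation}
Indeed, after $\sigma$-conjugation there is an $r$ such that $r\nu_b$ is a cocharacter fixed by $\sigma^r$ and $(b\sigma)^r=(r\nu_b)(p)\sigma^r$. Then $(bF_0)^r=(r\nu_b)(p)F_0^r$.

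Let $S$ be a perfectoid space over $\bk$. For $S=\Spa(R,R^+)$ with pseudo-uniformizer $t$, let $\cY_{[0,\infty)}(S)$ be the locus $[t]\ne0$ in $\Spa W(R^+)$, and let $\cY_{(0,\infty)}(S)$ be the part where also $p\neq0$. These constructions glue. The quotient of $\cY_{(0,\infty)}(S)$ by its Frobenius $\varphi$ is the Fargues--Fontaine curve $X_S$. A point $g$ of $H$ over $\cY_{(0,\infty)}(S)$ defines an $H$-bundle $\sE_g$ on $X_S$, by descent along $g\varphi$. An isocrystal of slope $s$ gives a semistable vector bundle of slope $-s$.

\begin{theorem}[{\cite{Far20}, \cite[Theorem~III.2.4]{FS21}, \cite[Lemma~10.13]{Sch17}}]\label{thm:FF}
Every $H$-bundle on $X_C$ is isomorphic to $\sE_b$ for a unique $b\in B(H)$. If an $H$-bundle on $X_S$ is trivial at every geometric point of $S$, then its trivializations form a pro-\'etale $H(\Q_p)$-torsor $\wt S\to S$.

The space $\wt S$ is perfectoid and $\wt S\to S$ is open. It is the limit of its quotients by compact open subgroups, which are \'etale over $S$ with finite \'etale transition maps.
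\end{theorem}

\begin{theorem}[{\cite[2.16, 2.32]{RZ96}, \cite[Theorem~25.1.2]{SW20}}]\label{thm:SW}
Let $\mathbb X$ be a $p$-divisible group over $\bk$ with isocrystal $(N,F_0)$, and let $\cM_{\mathbb X}$ be the fibre over $\bk$ of its Rapoport--Zink space. This formal scheme is locally formally of finite type, and the irreducible components of its reduced subscheme are projective.

For a perfectoid space $S$ over $\bk$, the Dieudonn\'e functor identifies maps $S\to\cM_{\mathbb X}$ with triples $(\sN,F,\iota)$ of the following kind:
\begin{itemize}
\item $\sN$ is a vector bundle on $\cY_{[0,\infty)}(S)$;
\item $F\colon\varphi^*\sN\to\sN$ is injective, and its cokernel is a vector bundle on $S=\{p=0\}$ of the same rank as for $\mathbb X$;
\item $\iota$ is an isomorphism of $(\sN,F)$ with $(N\otimes\cO,F_0)$ over $\cY_{(0,\infty)}(S)$.
\end{itemize}
\end{theorem}

We use covariant Dieudonn\'e modules with slopes in $[0,1]$; the Frobenius in \cite{SW20} is $F/p$. The identification respects duals, products and self-quasi-isogenies. It follows that $f\in\operatorname{Hom}(\mathbb X,\mathbb X')\otimes\Q$ lifts to the $p$-divisible groups attached to two triples if and only if it carries $\sN$ into $\sN'$. To see this, let $\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$ act on $\cM_{\mathbb X\times\mathbb X'}$.

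\section{Proof of Theorem \ref{thm:A}}\label{s:proofA}

We begin with a supply of group actions.

\begin{lemma}\label{lem:HT}
Let $I$ be a semisimple $\Q$-group with $I(\R)$ compact, and let $b\in I(L)$. Let $\Omega$ be a Galois orbit of irreducible representations of $I_{\Qbar}$, on each of which $\nu_b$ has width at most $1$. Then $I$ acts on a polarized abelian variety $B$ over $\bk$, commuting with a $\dagger$-stable CM field $K\subset\End^0(B)$, so that:
\begin{enumerate}
\item the slopes of $bF_0$ on the isocrystal of $B$ lie in $[0,1]$;
\item each $K$-eigenspace of $V_\ell B\otimes\Qbar_\ell$ is a multiple of a member of $\Omega$, and every member appears.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_0$ be the irreducible $\Q$-representation whose geometric constituents form $\Omega$. Since $I(\R)$ is compact, $\End_I(U_0)$ has a positive involution. Its centre $K_0$ is therefore totally real or CM. Choose a CM field $K\supset K_0$ and put $U=U_0\otimes_{K_0}K$. Again by compactness, $U$ carries an invariant totally positive hermitian form.

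For a place $v\mid p$ of $K$, let $-a_v$ and $a'_v$ be the smallest and largest weights of $\nu_b$ on $U\otimes_KK_v$. The geometric constituents of this representation are conjugate over $\Q_p$, so $\nu_b$ has the same weights on all of them. Thus $a_v+a_v'\le1$. The hermitian form gives $a_{\bar v}=a'_v$. The rational numbers $s_v=(1+a_v-a'_v)/2$ therefore satisfy
\[
0\le a_v\le s_v\le1-a'_v\le 1,\qquad s_v+s_{\bar v}=1.
\]
Any such system of normalized valuations is that of a Weil number in $K$. Honda--Tate theory gives an abelian variety $X$ over $\bk$ with $K\subset\End^0(X)$, whose isocrystal has $v$-component of slope $s_v$. Polarize $X$ so that $\dagger$ induces complex conjugation on $K$ \cite[Lemma~9.2]{Kot92}. Take $B=U\otimes_KX$, polarized by means of the hermitian form. Then (2) is clear, and (1) follows from \eqref{eq:slopes}.
\end{proof}

Now let $H$ be a simply connected $\Q_p$-simple group and let $b\in H(L)$. Put $\fh=\Lie H\otimes L$ and $\Phi=\Ad(b)\sigma$. Write $\fh=\bigoplus_s\fh_s$ for the slope decomposition, and put $\fu=\bigoplus_{s>0}\fh_s$. The \emph{degree} of $\fu$ is the sum of its slopes, which is an integer.

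\begin{lemma}\label{lem:degree}
If $H$ is isotropic and $\nu_b$ is nontrivial, then $\fu$ has degree at least $2$.
\end{lemma}

\begin{proof}
Suppose that the degree is $1$. Then $\fu$ is simple, so $\nu_b$ takes only one positive value on the roots. We take $\nu_b$ dominant. In each geometric simple factor it is then nonzero on exactly one simple root $\alpha_i$, and this root has coefficient $1$ in the highest root. These nodes form one Galois orbit. Let $\chi$ be the sum of the corresponding $\omega_i$. The sum of the roots in $\fu$ is $h\chi$, where $h$ is as follows:
\[
\begin{array}{c|cccccc}
\text{type}&A_{n-1}&B_n\ (n\ge2)&C_n\ (n\ge2)&D_n\ (n\ge4)&E_6&E_7\\ \hline
h&n&2n-1&n+1&2n-2&12&18\\
\text{order of the centre}&n&2&2&4&3&2
\end{array}
\]
Hence $\langle\chi,\nu_b\rangle=1/h$. By Theorem~\ref{thm:Kot}(b),(c), this number equals $\langle\chi,\mu\rangle$, where $\mu$ is a cocharacter of the adjoint torus that represents the invariant $\kappa_0$ of the inner form $H$. So $h$ divides the order of the centre, and the type is $A_{n-1}$ with $i$ prime to $n$.

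A nontrivial symmetry of the diagram cannot fix such a node. Thus $H$ is a Weil restriction of $\SL_1(D)$, where $D$ is central simple of degree $n$. The equality $\langle\chi,\mu\rangle=1/n$ shows that $\kappa_0$ generates $\Z/n\Z$. Hence $D$ is a division algebra and $H$ is anisotropic, a contradiction.
\end{proof}

Let $\bB$ be the ring of functions on $\cY_{(0,\infty)}(C)$.

\begin{lemma}\label{lem:equation}
Let $r,d\ge1$, and let $a=\sum_{i=0}^{d-1}p^i[x_i]$ with $x_i\in C$. If $a=z-p^d\varphi^r(z)$ for some $z\in\bB$, then $|x_i|\le1$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $a\ne0$. The ring $\bB$ has Gauss valuations $v_\tau$ for $\tau>0$, with $v_\tau(a)=\min_i(v(x_i)+i\tau)$. The function $w(\tau)=v_\tau(z)$ is concave and piecewise linear \cite[\S1.6]{FF18}. With $q=p^r$ we have
\[
w_1(\tau):=v_\tau(p^d\varphi^rz)=d\tau+q\,w(\tau/q).
\]
By concavity, every slope of $w_1-w$ is at least $d$. So $w_1-w$ has at most one zero, and $v_\tau(a)=\min(w,w_1)(\tau)$ for all $\tau$. At a zero, the slope of this minimum would drop by at least $d$. That is impossible, since the slopes of $v_\tau(a)$ lie in $[0,d-1]$. Hence $w_1>w$ everywhere, and $w(\tau)=v_\tau(a)$. Letting $\tau\to0$ gives $(q-1)\min_iv(x_i)\ge0$.
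\end{proof}

\begin{proposition}\label{prop:family}
Suppose that $H$ is isotropic and that $b$ is minimal among the nontrivial classes in $B(H)$. Then there are $e_1,e_2\in\fu$ with the following property. For every $j\ge0$, every $C$, and all $x,y\in C$ with $\max(|x|,|y|)>1$, the bundle $\sE_{ub}$ on $X_C$ is trivial, where
\[
u=\exp(p^j[y]e_2)\exp(p^j[x]e_1).
\]
\end{proposition}

\begin{proof}
Decompose $\fu$ into simple isocrystals. A summand of rank $r$ and degree $d$ has a generator $e$ with $\Phi^re=p^de$. If there are at least two summands, let $e_1,e_2$ be such generators of two of them, with slopes $s_1\le s_2$. If there is only one, then $d\ge2$ by Lemma~\ref{lem:degree}, and we take $e_1=e$ and $e_2=pe$.

Write $\sE_{ub}\simeq\sE_{b'}$. On any representation $V$, the operator $ub\varphi$ preserves the filtration $V_{\ge s}$ defined by $\nu_b$, and it agrees with $b\varphi$ on the graded pieces. Comparing Harder--Narasimhan polygons gives $b'\le b$. By minimality, it suffices to rule out $b'=b$.

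We first normalize $u$. If $s_1=s_2$ or $|x|>1$, put $s=s_1$. Otherwise $|x|\le1<|y|$, and we put $s=s_2$. In the latter case write $u=u_2u_1$ as in the statement. The product $n=u_1\Phi(u_1)\Phi^2(u_1)\cdots$ converges in $\exp(\fu\otimes W(\cO_C)[1/p])$, because $\Phi$ has positive slopes on $\fu$. It satisfies $n=u_1\Phi(n)$, so replacing $u$ by $n^{-1}u_2n$ does not change the bundle.

In every case we now have $\log u\equiv a$ modulo $\fh_{>s}\otimes\bB$, with $a\in\fh_s\otimes\bB$. Moreover, the component of $a$ in some simple summand is $p^ja_0e$, where $a_0$ has the form in Lemma~\ref{lem:equation} and one of its digits has absolute value greater than $1$.

Suppose that $b'=b$. The adjoint bundle of $\sE_{ub}$ has a filtration with semistable quotients of increasing slopes, and it has the same Harder--Narasimhan polygon as their sum. Such a filtration splits. Indeed, the first step of the Harder--Narasimhan filtration maps to the last quotient with a kernel that is semistable of the largest slope. This kernel is therefore zero, so the map is an isomorphism, and we conclude by induction.

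The derivative $\dot\nu\in\fh_0$ of $\nu_b$ is $\Phi$-invariant. By the splitting, it lifts to an $\Ad(u)\Phi$-invariant element $\dot\nu+z$ with $z\in\fu\otimes\bB$. As $[a,\dot\nu]=-sa$, the components of slope $s$ satisfy
\[
z_s-\Phi z_s=-sa.
\]
In the basis $e,\Phi e,\dots,\Phi^{r-1}e$ of the chosen summand, the first coordinate $z_0$ of $z_s$ then satisfies $z_0-p^d\varphi^r(z_0)=-sp^ja_0$. This contradicts Lemma~\ref{lem:equation}.
\end{proof}

The last preparation is the Liouville theorem.

\begin{lemma}\label{lem:Liouville}
Assume that $|C^\times|=\R_{>0}$. Let $T$ be the perfection of the analytic affine line over $C$, with coordinate $y$. Let $J$ be a locally profinite group, $\wt T\to T$ a pro-\'etale $J$-torsor, and $\Gamma\subset J$ a cocompact subgroup. If $f\in\cO(\wt T)$ is $\Gamma$-invariant and $|yf|$ is bounded, then $f=0$.
\end{lemma}

\begin{proof}
By cocompactness, the preimage of a closed disc is covered by the $\Gamma$-translates of finitely many affinoids. Since $|f|$ tends to zero as $|y|\to\infty$, it attains its supremum over the points of rank one. Suppose that $f\ne0$, and rescale so that this supremum is $1$.

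Locally $\wt T$ is a limit of perfections of rigid affinoids along finite \'etale covers. Hence $\cO^+=\cO^\circ$ on $\wt T$, and $|f|\le1$ also at the points of higher rank. The set $U=\{|f|\ge1\}$ is open and nonempty. Its image $U_0$ in $T$ is open, and it is quasi-compact by the first sentence of the proof.

We claim that $U_0$ is stable under specialization. Let $z\in U$ have rank one. Let $\wt\kappa$ be the residue field of its valuation ring, and let $\wt C$ be that of $\cO_C$. Both $T$ and $\wt T$ are partially proper over $C$. So every valuation ring of $\wt\kappa$ containing $\wt C$ defines a specialization of $z$, and these points cover all specializations of the image of $z$ in $T$. The residue class of $f$ is nonzero and lies in all these valuation rings. It is therefore algebraic over $\wt C$, hence a unit in all of them. This proves the claim, since $U$ contains the rank one generization of each of its points.

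A quasi-compact open subset of $T$ that is stable under specialization is closed. But $T$ is connected and not quasi-compact, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
\emph{Step 1. Reductions.}
The characters of $I$ on $N$ and on all the $V_\ell A_0$ coincide and are defined over $\Q$. By Theorem~\ref{thm:indep}, we may therefore choose $\ell$ so that $I_{\Q_\ell}$ is split, and we may use any function field over $\bk$ as the base. The group $I(\R)$ is compact because $\dagger$ is positive.

By \eqref{eq:slopes}, $\nu_b$ has width at most $1$ on each geometric constituent of $N$, and these constituents form a Galois-stable set. Each of them is a tensor product of representations of the simple factors of $I_{\Qbar}$, and widths add under tensor products. So Lemma~\ref{lem:HT} applies to the Galois orbits of the nontrivial tensor factors. It gives abelian varieties $B_\beta$ with CM fields $K_\beta$. Replace $A_0$ by $A_0\times\prod B_\beta$. We obtain:
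\begin{equation}\label{eq:separate}
\begin{gathered}
\text{for each simple factor of $I_{\Q_\ell}$, there is a $K_\beta$-eigenspace of some}\\
\text{$V_\ell B_\beta\otimes\Qbar_\ell$ on which this factor, and no other, acts nontrivially.}
\end{gathered}
\end{equation}
The algebra $\Q\times\prod K_\beta$ will act on the abelian variety that we construct. Its first idempotent will cut out the one required by the theorem. After an isogeny, we assume that the polarization $\lambda_0$ of $A_0$ is principal.

In each $\Q_p$-simple factor where $\nu_b$ is nontrivial, replace $b$ by a minimal nontrivial class below it. Such a class exists because the degree of $\fu$ strictly decreases along a descending chain. In the other factors take $b=1$. Hypothesis (ii) still holds, by \eqref{eq:slopes}.

Since the slopes of $bF_0$ lie in $[0,1]$, there is a lattice $N^\circ\subset N$, self-dual for $\lambda_0$, with $pN^\circ\subset bF_0N^\circ\subset N^\circ$; see \cite{KR03}. Let $\fo$ be a $\dagger$-stable order in $\Q\times\prod K_\beta$ that acts on both $A_0$ and $N^\circ$.

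\smallskip
\emph{Step 2. Moduli spaces.}
Let $\cK_n\subset\Sp(T_\ell A_0)$ be the principal congruence subgroup of level $\ell^n$. Let $\Gamma'\subset I(\Q)$ consist of the elements that preserve $T_{\ell'}A_0$ for all $\ell'\ne p,\ell$. Let $\Gamma\subset\Gamma'$ be the preimage of $\cK_2$, and let $\ol\Gamma\subset\cK_2$ be the closure of its image. As $I(\R)$ is compact, the adelic quotient of $I$ is compact \cite[Theorem~5.5]{PR94}. Hence $\Gamma$ is cocompact in $I(\Q_p)$, and $\Gamma'$ is cocompact in $I(\Q_p)\times I(\Q_\ell)$.

Fix an isomorphism $\Z_\ell(1)\simeq\Z_\ell$ over $\bk$. For $n\ge2$, let $\cP_n$ be the $\bk$-scheme classifying principally polarized abelian schemes $A$ together with
\begin{itemize}
\item a homomorphism $\fo\to\End(A)$ that respects $\dagger$;
\item a symplectic isomorphism $\eta\colon T_\ell A_0\to T_\ell A$, given modulo $\ol\Gamma\cK_n$.
\end{itemize}
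It is finite over the Siegel moduli space of level $\ell^2$ (cf.\ \cite[\S5]{Kot92}). Indeed, endomorphism schemes are unramified and satisfy the valuative criterion of properness. The Hilbert polynomial of the graph of $\alpha\in\fo$ is determined by the characteristic polynomial of $\alpha^\dagger\alpha$, by \cite[Corollary~1.7]{Hu24}, and there are finitely many possibilities for the latter.

A power of the Hodge line bundle extends to an ample line bundle on the minimal compactification of the Siegel space \cite[\S V.2]{FC90}. By Zariski's main theorem, $\cP_n$ is open in a scheme $\ol\cP_n$ finite over that compactification. We write $\sL$ for all pullbacks of this ample bundle.

Let $\cP_\infty$ classify the same data with an actual $\fo$-linear isomorphism $\eta$. The maps $\cP_\infty\to\cP_n$ are integral, and $I(\Q_\ell)$ acts on $\cP_\infty$ from the right through $\ell$-power isogenies.

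Let $\cM$ be the closed formal subscheme of $\cM_{A_0[p^\infty]}$ where the action of $\fo$ lifts and $\lambda_0$ lifts to an isomorphism. Transporting $A_0$ along the universal quasi-isogeny gives the uniformization map $\Theta\colon\cM\to\cP_\infty$ of \cite[Chapter~6]{RZ96}. It satisfies
\begin{equation}\label{eq:equiv}
\Theta(\gamma z)=\Theta(z)\gamma^{-1}\qquad(\gamma\in\Gamma').
\end{equation}
In particular, each induced map $\Theta_n\colon\cM\to\cP_n$ is $\Gamma$-invariant. By the Serre--Tate theorem, $\Theta_n$ is an isomorphism on complete local rings at closed points.

\smallskip
\emph{Step 3. The analytic family.}
Let $S$ be the perfectoid space obtained by gluing
\[
\Spa\bk((x^{-1/p^\infty}))\langle(y/x)^{1/p^\infty}\rangle
\quad\text{and}\quad
\Spa\bk((y^{-1/p^\infty}))\langle(x/y)^{1/p^\infty}\rangle
\]
along $|x|=|y|$. It is quasi-compact. It classifies pairs of functions $x,y$ with $\max(|x|,|y|)>1$ at every point of rank one.

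Let $u$ be the product of the elements given by Proposition~\ref{prop:family} for the $\Q_p$-simple factors where $b\ne1$. We take $j$ so large that $u$ is an automorphism of $\sN=N^\circ\otimes\cO$ on $\cY_{[0,\infty)}(S)$. Put $F=ubF_0$. The cokernel of $F$ is a free $\cO_S$-module.

By Proposition~\ref{prop:family} and Theorem~\ref{thm:FF}, the trivializations of $\sE_{ub}$ form an $I(\Q_p)$-torsor $\wt S\to S$. Over $\wt S$ we obtain an isomorphism $\iota$ from $(\sN,F)$ to $(N\otimes\cO,F_0)$ on $\cY_{(0,\infty)}$. It is given by a point of $I$, so it respects $\lambda_0$ and $\fo$. Theorem~\ref{thm:SW} now yields an $I(\Q_p)$-equivariant map
\[
\wt S\longrightarrow\cM.
\]
Up to a Frobenius twist, the Hodge line bundle on $\wt S$ is the determinant of the cokernel of $F$. This cokernel is free and comes from $S$. Hence $\sL$ has a $\Gamma$-invariant nowhere vanishing section $h$ on $\wt S$.

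A point of rank one of $\wt S$, with complete valuation ring $\cO_z$, gives a map $\Spec\cO_z\to\cP_\infty$. We call the images of the generic and closed points its \emph{support} and \emph{centre}. At the centre, the abelian variety is $\fo$-linearly isogenous to $A_0$. At the support its Frobenius is $ubF_0$, which has the same slopes as $bF_0$ on each isogeny factor defined by $\fo$.

Let $Y_\infty\subset\cP_\infty$ be the Zariski closure of the set of supports. It is $\Gamma'$-stable by \eqref{eq:equiv}. Let $Y_n\subset\cP_n$ be its image, and let $\ol Y_n\subset\ol\cP_n$ be the closure, both with reduced structure. All the $Y_n$ have the same dimension $\delta$.

\smallskip
\emph{Step 4. The degree of $\ol Y_n$ with respect to $\sL$ is bounded independently of $n$.}
By cocompactness, $\wt S$ is covered by the $\Gamma$-translates of finitely many affinoids $\Spa(R,R^+)$. We choose each of them over one of the two charts of $S$, so that it has the pseudo-uniformizer $t=1/x$ or $t=1/y$. We also require that it map to an affine open subset of $\cM$ on which $\sL$ has a generator.

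Let $Z$ be the union of the irreducible components of $\cM_{\rm red}$ that meet these affine open subsets. It is proper over $\bk$. Let $\sJ\subset\cO_\cM$ be its ideal, and let $\sI\subset\cO_\cM$ be generated by the ideal of $Y_2$. On each chosen affinoid, $\sI$ maps to zero and $\sJ$ maps to topologically nilpotent elements. So there are integers $c_1,c_2\geq1$ such that, on each of them,
\[
\sJ^{c_1}R^+\subset tR^+\qquad\text{and}\qquad h^{-1}\in t^{-c_2}R^+,
\]
where $h$ is expressed in the chosen generator. Put $c=c_1(c_2+1)$. Let $Z_m\subset\cM$ be the proper scheme defined by $\sI+\sJ^{cm}$. None of these data depends on $n$.

Let $m\ge1$, and suppose that the pullback of $s\in H^0(\ol\cP_n,\sL^m)$ to $Z_m$ is zero. The function $f=\Theta_n^*s/h^m$ on $\wt S$ is $\Gamma$-invariant, and it lies in $t^mR^+$ on each chosen affinoid. Therefore $|xf|\le1$ and $|yf|\le1$ on all of $\wt S$. Let $z\in\wt S$ have rank one, say with $|x(z)|>1$. Choose $C$ containing its completed residue field, with $|C^\times|=\R_{>0}$. Fixing $x=x(z)$ and letting $y$ vary maps the whole affine line $T$ to $S$. Lemma~\ref{lem:Liouville}, applied to the pullback of $\wt S$, gives $f(z)=0$. Thus $s$ vanishes at every support, and hence on $\ol Y_n$.

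For fixed $n$ and large $m$, every section of $\sL^m$ on $\ol Y_n$ extends to $\ol\cP_n$. We have therefore proved that
\begin{equation}\label{eq:count}
h^0(\ol Y_n,\sL^m)\le h^0(Z_m,\sL^m)\qquad(m\gg0).
\end{equation}
To estimate the right side, put $\mathscr G_i=(\sI+\sJ^i)/(\sI+\sJ^{i+1})$. Let $Q$ be the projective completion of the cone $\Spec\bigoplus_i\mathscr G_i$ over $Z$. The complete local rings of $\cO_\cM/\sI$ are complete local rings of $Y_2$, so $Q$ is proper of dimension at most $\delta$. For large $m$,
\[
h^0(Z_m,\sL^m)\le\sum_{i\le cm}h^0(Z,\mathscr G_i\otimes\sL^m)
=h^0\bigl(Q,(\cO_Q(c)\otimes\sL)^m\bigr)=O(m^\delta).
\]
The implied constant does not depend on $n$. Dividing \eqref{eq:count} by $m^\delta$ and letting $m\to\infty$ proves the assertion.

\smallskip
\emph{Step 5. The monodromy Lie algebra is an ideal of $\Lie I_{\Q_\ell}$.}
Let $\xi\in Y_\infty$ lie over the generic point of a component $Y$ of $Y_2$ of dimension $\delta$. Let $\xi_n$ be its image in $Y_n$, and let $A$ be the abelian variety over $\bk(\xi_2)$. The point $\xi$ identifies $T_\ell A$ with $T_\ell A_0$. Let $\fm(\xi)\subset\End(V_\ell A_0)$ be the Lie algebra of the monodromy group of $A$ under this identification.

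By Step 4, the degrees $[\bk(\xi_n):\bk(\xi_2)]$ are bounded, so these fields are eventually constant. An open subgroup of the Galois group therefore acts through $\bigcap_n\ol\Gamma\cK_n=\ol\Gamma$. Hence $\fm(\xi)\subset\Lie I_{\Q_\ell}$.

Since $\fm(\xi)$ is semisimple, the trace form is nondegenerate on it. Let $P(\xi)$ be the orthogonal projector of $\End(V_\ell A_0)$ onto it. The norm of $P(\xi)$, relative to the lattice $\End(T_\ell A_0)$, depends only on $Y$.

For $\gamma\in\Gamma'$, the point $\xi\gamma\in Y_\infty$ again has transcendence degree $\delta$. So it lies over the generic point of one of the finitely many components of $Y_2$ of that dimension. Monodromy is invariant under isogeny, whence $P(\xi\gamma)=\gamma^{-1}\cdot P(\xi)$. The $\Gamma'$-orbit of $P(\xi)$ is thus bounded. By cocompactness, so is its $I(\Q_\ell)$-orbit.

A bounded polynomial on $\Q_\ell$ is constant, so every root subgroup fixes $P(\xi)$. These subgroups generate the split group $I_{\Q_\ell}$. Therefore $\fm(\xi)$ is an ideal.

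\smallskip
\emph{Step 6. No simple factor is missing.}
Suppose that $\fm(\xi)$ omits a simple factor. Choose $B_\beta$ for this factor as in \eqref{eq:separate}, and let $B$ be the corresponding isogeny factor of $A$. Then $\fm(\xi)$ acts trivially on an entire $K_\beta$-eigenspace of $V_\ell B\otimes\Qbar_\ell$.

After a finite extension of $\bk(\xi_2)$, the Lang--N\'eron theorem identifies the invariants of $\fm(\xi)$ in $V_\ell B$ with the rational Tate module of the $\bk$-trace of $B$. The field $K_\beta$ acts on this trace. Both rational Tate modules are free over $K_\beta\otimes\Q_\ell$, and they share an eigenspace, so they are equal. Thus $B$ becomes isogenous to a constant abelian variety, and its Newton polygon is the same at all points of $Y$.

On the other hand, $Y$ contains the image of a support, and hence that of its centre. At these two points the slopes are those of $bF_0$ and of $F_0$ on the isocrystal of $B_\beta$. By (ii), $\nu_b$ acts nontrivially on this isocrystal. Its weights on each isoclinic part have sum zero, since $I$ is semisimple. By \eqref{eq:slopes}, the sum of the squares of the slopes is strictly larger for $bF_0$ than for $F_0$. This is a contradiction.

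Hence $\fm(\xi)=\Lie I_{\Q_\ell}$, and the monodromy group of $A$ is the image of $I$.
\end{proof}

\section{Proof of Corollaries \ref{cor:A} and \ref{cor:B}}\label{s:cor}

Let $G$ be a split simply connected simple group over $\Q$. Twist it by its Chevalley involution over an imaginary quadratic field in which $p$ splits. The resulting form $I$ is compact over $\R$ and split over $\Q_p$. The Galois group acts on its irreducible representations through duality.

Apply Theorem~\ref{thm:Kot}(b) to $\mu=\alpha_i^\vee$ and the maximal Levi subgroup that omits the node $i$. This gives $b\in I(L)$ with
\begin{equation}\label{eq:nu}
\nu_b=\omega_i^\vee/\langle\omega_i,\omega_i^\vee\rangle.
\end{equation}
Here $\langle\chi,\omega_i^\vee\rangle$ is the coefficient of $\alpha_i$ in $\chi$. The widths in Table~\ref{table} can thus be read from the plates in \cite{Bou68}.

\begin{table}[ht]
\caption{Faithful representations of small width}\label{table}
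\begin{tabular}{|c|c|c|c|}
\hline
$G$&$\nu_b$&$\Lambda$&width\\ \hline
$\Sp_{2n}$, $n\ge2$&$2\omega_n^\vee/n$&standard&$2/n$\\
$\mathrm{Spin}_n$, $n\ge7$&$\omega_1^\vee$&spin, or both half-spin&$1$\\
$G_2$&$\omega_2^\vee/2$&$7$&$1$\\
$F_4$&$\omega_2^\vee/6$&$26$&$2/3$\\
$E_6$&$\omega_4^\vee/6$&$27$ and its dual&$2/3$\\
$E_7$&$\omega_4^\vee/12$&$56$&$1/2$\\
$E_8$&$\omega_4^\vee/30$&$248$&$2/5$\\ \hline
\end{tabular}
\end{table}

\begin{proof}[Proof of Corollary \ref{cor:A}]
The product of two families over the product of their bases has the product monodromy group. By Theorem~\ref{thm:indep}, it is therefore enough to treat simple groups. For those in Table~\ref{table}, apply Lemma~\ref{lem:HT} to the Galois orbits in $\Lambda$, and apply Theorem~\ref{thm:A} to the product of the resulting abelian varieties.

For $\SL_n$ with $n\ge3$, let $I$ be the special unitary group of $\sum x_i\bar x_i$ over an imaginary quadratic field in which $p$ is inert. It is quasi-split over $\Q_p$. Theorem~\ref{thm:Kot}(b), with $M$ the maximal torus, gives $\nu_b=(\alpha_1^\vee+\alpha_{n-1}^\vee)/2$. This has width $1$ on the standard representation and on its dual, so the same argument applies. Finally, a non-isotrivial elliptic curve has monodromy group $\SL_2$.
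\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
These three groups have trivial centre and no diagram automorphisms. So the representation $V$ in Table~\ref{table} is defined over $\Q$ for the form $I$, and it has an invariant positive definite quadratic form. Let $X$ be a supersingular elliptic curve over $\bk$, and put $A_0=V\otimes_\Q X$. The weights of $\nu_b$ on $V$ lie in $[-1/2,1/2]$. By \eqref{eq:slopes}, Theorem~\ref{thm:A} applies and gives an abelian variety of dimension $\dim V$.

Conversely, all irreducible representations of these groups are orthogonal. They therefore have even multiplicity in the symplectic space $V_\ell A\otimes\Qbar_\ell$. Since $V$ is the smallest nontrivial one, we get $\dim A\ge\dim V$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{s:proofB}

Consider an abelian scheme over a smooth geometrically connected curve $X$ over a finite field of characteristic $p$. After passing to a finite \'etale cover, we may assume that the Zariski closure $\widehat G$ of the arithmetic fundamental group, acting on $H^1$ with coefficients in $\Qbar_\ell$, is connected. It is reductive by the theorem of Zarhin and Mori, and its derived group is the monodromy group. We regard its representations as lisse sheaves on $X$. The theory of companions gives the following.

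\begin{theorem}[{\cite{Laf02,Abe18}; see \cite{Dri18} and \cite[\S4]{DA20}}]\label{thm:comp}
A representation of $\widehat G$ is determined by its system of characteristic polynomials of Frobenius. Their coefficients lie in a number field, and $\Gal(\Qbar/\Q)$ permutes the systems that occur.

The semisimple overconvergent $F$-isocrystals on $X$ with coefficients in $\Qbar_p$ that have these systems of polynomials form a Tannakian category with a connected reductive group. Matching polynomials identifies its Grothendieck semiring with that of $\widehat G$.
\end{theorem}

We also use \cite[Theorem~1.2]{KLV14}: an isomorphism between the Grothendieck semirings of two connected reductive groups comes from a unique isomorphism of based root data.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $(I,b)$ be a Newton datum such that $I_{\Q_p}$ has no anisotropic simple factor. Apply Lemma~\ref{lem:HT} to each Galois orbit in $\Lambda$, and let $A_0$ be the product. Theorem~\ref{thm:A} shows that $(G,\Lambda)$ occurs.

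Conversely, suppose that $(G,\Lambda)$ occurs. By Theorem~\ref{thm:indep}, it comes from an abelian scheme over a curve $X$ as above. The results just quoted give a continuous action of $\Gal(\Qbar/\Q)$ on the based root datum of $\widehat G$. This action preserves $\Lambda$, because the characteristic polynomials on $H^1$ are rational. It defines a quasi-split $\Q$-form $G^*$ of $G^{\rm ad}$. Representations of $G^{\rm ad}$ are pure of weight zero, so complex conjugation acts on them by duality. Hence the compact real form is an inner form of $G^*_\R$.

Let $\mathscr T$ be the $\Q_p$-linear Tannakian category of overconvergent $F$-isocrystals whose extension to $\Qbar_p$ corresponds to a representation of $G^{\rm ad}$. An adjoint group acts simply transitively on its pinnings. So a fibre functor of $\mathscr T$ over $\Qbar_p$, together with a pinning of its automorphism group, is unique up to unique isomorphism. It therefore descends to $\Q_p$. The resulting quasi-split group is $G^*_{\Q_p}$, since both Galois actions on the Dynkin diagram are induced by the action on characteristic polynomials.

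Let $x$ be a closed point of $X$, with residue field of order $q_x$. Taking the fibre at a geometric point over $x$ is a tensor functor from $\mathscr T$ to isocrystals over $\bk$. It defines a class $b_x\in B(G^*_{\Q_p})$. On any representation of $G^{\rm ad}$, the weights of $\nu_{b_x}$ are the valuations of the eigenvalues of Frobenius, normalized by $v(q_x)=1$. For an irreducible constituent $V$ of $H^1$, the eigenvalues of Frobenius have valuations in $[0,1]$. Applying the preceding description to $\End(V)$ shows that $\nu_{b_x}$ has width at most $1$ on $V$.

We now choose $x$. The eigenvalues of Frobenius on $\Lie G$ are ratios of eigenvalues on $H^1$. They have bounded degree over $\Q$, and absolute value $1$ at all places not above $p$. In particular, only finitely many roots of unity can occur among them. Since $\widehat G$ is connected, Chebotarev's theorem gives an $x$ such that Frobenius has, on each simple ideal of $\Lie G$, an eigenvalue that is not a root of unity.

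On the Lie algebra of a $\Q$-simple factor of $G^*$, the eigenvalues form a Galois-stable set. By Kronecker's theorem, one of them has nonzero valuation at the chosen place above $p$. Thus $\nu_{b_x}$ is nontrivial on every $\Q$-simple factor.

Finally, the map $H^1(\Q,G^*)\to H^1(\R,G^*)\times H^1(\Q_p,G^*)$ is surjective \cite[Theorem~1.7]{BH78}. So there is an inner form of $G^*$ that is compact over $\R$ and has invariant $\kappa(b_x)$ over $\Q_p$. Let $I$ be its simply connected cover. By Theorem~\ref{thm:Kot}(c),(d), there is $b\in I(L)$ with the same Newton cocharacter as $b_x$. Then $(I,b)$ is a Newton datum for $(G,\Lambda)$.

The last assertion of the theorem follows from Kneser's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Every $\Q_p$-form of $G$ is split, and every $\Lambda$ is Galois stable. Put $i=2,2,4$ for $G_2,F_4,E_8$, respectively. Then $c=\langle\omega_i,\omega_i^\vee\rangle$ is $2,6,30$. By the plates in \cite{Bou68}, each $\omega_i-\omega_j$ is a nonnegative combination of simple roots.

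Let $\nu$ be a nontrivial dominant Newton cocharacter, and choose $j$ with $\langle\alpha_j,\nu\rangle>0$. By Theorem~\ref{thm:Kot}(b), $\langle\omega_j,\nu\rangle$ is a positive integer. Hence $\langle\omega_i,\nu\rangle\ge1$. Averaging $\nu$ over the Weyl group of the Levi subgroup that omits $i$ gives $\langle\omega_i,\nu\rangle\,\omega_i^\vee/c$. On the representation with highest weight $\chi$, the width of $\nu$ is therefore
\[
2\langle\chi,\nu\rangle\ge2\langle\chi,\omega_i^\vee\rangle/c.
\]
Equality holds for the cocharacter \eqref{eq:nu}. By Theorem~\ref{thm:B}, $(G,\Lambda)$ occurs exactly when every highest weight $\chi$ in $\Lambda$ satisfies $\langle\chi,\omega_i^\vee\rangle\le c/2$.

For the three groups, the values of $\langle\omega_j,\omega_i^\vee\rangle$ are
\[
(1,2),\qquad(3,6,4,2),\qquad(10,15,20,30,24,18,12,6).
\]
The nonzero solutions are $\omega_1$ for $G_2$; $\omega_4,\omega_1$ for $F_4$; and $\omega_8,\omega_1,2\omega_8,\omega_7,\omega_2$ for $E_8$. These are the representations listed.
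\end{proof}

\begin{thebibliography}{KLV14}

\bibitem[Abe18]{Abe18} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[BH78]{BH78} A.~Borel and G.~Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. \textbf{298} (1978).

\bibitem[BJ26]{BJ26} M.~Broe and R.~Jiang, \emph{The Tate conjecture for abelian fourfolds}, arXiv:2611.30237.

\bibitem[Bou68]{Bou68} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.

\bibitem[B\"ul05]{Bul05} O.~B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. \textbf{15} (2005); arXiv:1305.1024.

\bibitem[B\"ul22]{Bul22} O.~B\"ultel, \emph{Further counterexamples to Zarhin's conjecture about microweights}, arXiv:2207.08706.

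\bibitem[Cha05]{Cha05} C.-L.~Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. \textbf{1} (2005).

\bibitem[Chi04]{Chi04} C.~Chin, \emph{Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[DA20]{DA20} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part 2, 1979.

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Dri18]{Dri18} V.~Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. \textbf{327} (2018).

\bibitem[Far20]{Far20} L.~Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. \textbf{156} (2020).

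\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FF18]{FF18} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FS21]{FS21} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Har68]{Har68} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[Hu24]{Hu24} F.~Hu, \emph{Eigenvalues and dynamical degrees of self-maps on abelian varieties}, J. Algebraic Geom. \textbf{33} (2024).

\bibitem[Kat90]{Kat90} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, 1990.

\bibitem[KLV14]{KLV14} D.~Kazhdan, M.~Larsen and Y.~Varshavsky, \emph{The Tannakian formalism and the Langlands conjectures}, Algebra Number Theory \textbf{8} (2014).

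\bibitem[Kot85]{Kot85} R.~Kottwitz, \emph{Isocrystals with additional structure}, Compos. Math. \textbf{56} (1985).

\bibitem[Kot92]{Kot92} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Kot97]{Kot97} R.~Kottwitz, \emph{Isocrystals with additional structure. II}, Compos. Math. \textbf{109} (1997).

\bibitem[KR03]{KR03} R.~Kottwitz and M.~Rapoport, \emph{On the existence of $F$-crystals}, Comment. Math. Helv. \textbf{78} (2003).

\bibitem[Laf02]{Laf02} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Nor83]{Nor83} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem[Pin98]{Pin98} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998).

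\bibitem[PR94]{PR94} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RR96]{RR96} M.~Rapoport and M.~Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compos. Math. \textbf{103} (1996).

\bibitem[RZ96]{RZ96} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, 1996.

\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, 2020.

\bibitem[Zar85]{Zar85} Yu.~G.~Zarhin, \emph{Weights of simple Lie algebras in the cohomology of algebraic varieties}, Math. USSR-Izv. \textbf{24} (1985).

\end{thebibliography}

\end{document}
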